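\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Real}{\operatorname{Re}}
\newcommand{\Imag}{\operatorname{Im}}
\newcommand{\half}{\tfrac12}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cP}{\mathcal P}
\newcommand{\bL}{\mathbf L}
\newcommand{\bG}{\mathbf G}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\ol}{\overline}

\title{Simple zeros of the zeta function of a cyclic cubic field}
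\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Conrey, Ghosh and Gonek proved in 1987, on the Riemann hypothesis, that a
positive proportion of the zeros of the zeta function of a quadratic field are
simple.  Assuming the Riemann hypothesis for Dirichlet $L$-functions, we prove
the same for every cyclic cubic field, and more generally for any product of
three distinct primitive Dirichlet $L$-functions.  Multiple zeros are detected
by a Wronskian formed from one half of the approximate functional equation.
\end{abstract}

\section{Introduction}

For a number field $K$, let $N_K(T)$ be the number of zeros of the Dedekind
zeta function $\zeta_K(s)$ with ordinate in $(0,T]$, counted with
multiplicity, and let $N_K^s(T)$ be the number of these that are simple.  Put
\[
 \kappa_K=\liminf_{T\to\infty}\frac{N_K^s(T)}{N_K(T)}.
\]
When $K$ is abelian one expects $\kappa_K=1$.  This combines two assertions:
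that the Dirichlet $L$-functions dividing $\zeta_K(s)$ have simple zeros, and
that they do not share them.  For quadratic fields, Conrey, Ghosh and Gonek
proved that there are infinitely many simple zeros \cite{CGG1}, and that
$\kappa_K\ge1/54$ on the Riemann hypothesis \cite{CGG2}.  To our knowledge,
$\kappa_K>0$ has not been established for any field of larger degree, even on
the generalised Riemann hypothesis; see \cite{LRTW,Zhang} and
Section~\ref{sec:history}.

We treat the abelian fields of degree three.  Throughout, GRH means the Riemann
hypothesis for all Dirichlet $L$-functions.

\begin{theorem}\label{thm:main}
Assume GRH.  There is an absolute constant $c>0$ such that $\kappa_K\ge c$ for
every cyclic cubic field $K$.
\end{theorem}

This follows from a simultaneous non-vanishing theorem, in which the character
modulo $1$ counts as primitive.

\begin{theorem}\label{thm:three}
Assume GRH.  There is an absolute constant $c>0$ with the following property.
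If $\chi_0,\chi_1,\chi_2$ are distinct primitive Dirichlet characters and $T$
is large in terms of their conductors, then at least $cT\log T$ zeros
$\rho=\half+i\gamma$ of $L(s,\chi_0)$ with $0<\gamma\le T$ satisfy
\begin{equation}\label{eq:good}
 L'(\rho,\chi_0)\,L(\rho,\chi_1)\,L(\rho,\chi_2)\ne0.
\end{equation}
\end{theorem}

\begin{remark}
Theorem~\ref{thm:three} also gives a positive proportion of simple zeros for
$\zeta_K(s)/\zeta(s)$ when $K$ is abelian of degree four.  The constant $c$ is
very small and we have not computed it.  The proof needs three factors of
degree one, and does not apply to non-normal cubic fields.
\end{remark}

\subsection{The Wronskian detector}

Write $L_j(s)=L(s,\chi_j)$.  The obvious way to prove \eqref{eq:good} is to
evaluate the sum of its left side over the zeros.  However the three factors
are conjugated, the resulting contour integral has a vertical side on which the
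functional equation must be applied at least twice.  This produces sums over
primes with non-linear phases such as $e(2\sqrt n)$, where $e(x)=e^{2\pi ix}$,
and the bound that GRH gives for them is not sufficient.

We therefore replace $L_0'(\rho)$ by a quantity to which no functional equation
need be applied.  On the critical line $L_0$ is approximately
$A+\vartheta\ol A$, where $A$ is a Dirichlet polynomial of length about
$T^{1/2}$ and $|\vartheta|=1$.  Hardy's function is thus twice the real part of
$\vartheta^{-1/2}A$.  The Wronskian of the real and imaginary parts of
$\vartheta^{-1/2}A$ vanishes at each multiple zero of the real part, and the
rotation cancels from it.  What remains is essentially a multiple of
\[
 \Omega(t)=2\Real\bigl(A(t)\ol{A^\dagger(t)}\bigr),
\]
where $A^\dagger$ is a second Dirichlet polynomial of the same length.

On GRH the sum of $\Omega L_1\ol{L_2}$ over the zeros can be evaluated when
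$A$, together with any mollifier, is shorter than $T^{1/2}$ by a power of $T$.
This just fails to include the case needed.  We shorten $A$ to length
$T^{1/2-\delta}$, which leaves a central piece $C$ of the approximate
functional equation to be bounded in absolute value.  The proof succeeds
because $\Omega$ has the mean value of a second moment, whereas the error made
by omitting $C$ is only as large as a product of three first moments.

\subsection{Summary of the paper}

With mollifiers of length $T^\eta$ and $\delta=\eta^{9/10}$, the mollified
average of $\Omega L_1\ol{L_2}$ over the zeros is $\gg\eta^{-1}$, while the
multiple zeros contribute $O(\eta^{-9/10})$.  For a small fixed $\eta$, the
zeros satisfying \eqref{eq:good} therefore carry most of the average, and a
second-moment bound shows that they have positive density.

Section~\ref{sec:history} discusses earlier methods.
Section~\ref{sec:reduction} constructs the detector and states the mean-value
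estimates.  Section~\ref{sec:random} collects the Euler-product calculations.
Sections~\ref{sec:first} and~\ref{sec:mainterm} evaluate the first moment.
Section~\ref{sec:upper} proves the upper bounds and ends with the proofs of the
theorems.  Appendix~\ref{app:majorant} constructs the polynomial majorant used
there.

\section{Historical context: pair correlation and discrete moments}
\label{sec:history}

\subsection{Levinson's method and pair correlation}

Levinson's method gives a positive proportion of simple zeros of $\zeta(s)$, as
Heath-Brown and Selberg observed \cite{HB}, and Montgomery obtained two thirds
from pair correlation on the Riemann hypothesis \cite{Montgomery}.  The
proportion two thirds is now known unconditionally for each primitive Dirichlet
$L$-function \cite{AF}.  Results on the separate factors cannot give
Theorem~\ref{thm:main}, since they allow every zero to be shared by two
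factors.  De Laat, Rolen, Tripp and Wagner \cite{LRTW} applied pair correlation
to $\zeta_K(s)$ itself.  For cyclic cubic fields they bound the mean
multiplicity by $3.3232$ on GRH, and deduce that more than $27.9\%$ of the
zeros are distinct.  To produce simple zeros in this way would require a bound
below $2$.

\subsection{Discrete moments}

The theorems of Conrey, Ghosh and Gonek \cite{CGG1,CGG2} rest on mean values of
$L$-functions at the zeros of $\zeta(s)$.  The same method gives $19/27$ of the
zeros of $\zeta(s)$ as simple on the Riemann hypothesis \cite{CGG3,BHB}.  Banks
and Loftus \cite{BL} recently used it to show unconditionally that no
non-trivial linear combination of other primitive Dirichlet $L$-functions
vanishes at all zeros of a given one.

For the $L$-function of a holomorphic newform the corresponding first moment is
not available.  Milinovich and Ng \cite{MN} avoided it by showing, on the
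Riemann hypothesis for that $L$-function, that the two halves of the
approximate functional equation for $L'(s,f)$ have different mean squares over
the zeros.  They obtained $\gg T(\log T)^{-\eps}$ simple zeros.  Their
comparison also eliminates the factor from the functional equation, and it is
the closest precursor of our detector.  We need a pointwise identity in its
place, because the detector must be multiplied by the complex weight
$L_1\ol{L_2}$.

\subsection{Sources of the other ingredients}

The treatment of the first moment by additive twists follows
\cite{CGG2,CGG3}, with the Gaussian weight used by Conrey \cite{Conrey}.  The
mollifier built from $\zeta(s)^{-1/2}$ is Selberg's \cite{Selberg}; for its use
with one half of the functional equation, due to Zhuravlev, see
Pearce-Crump \cite{PC}.  The upper bounds use the method of Soundararajan
\cite{Sound} and Harper \cite{Harper}, which Kirila \cite{Kirila} adapted to
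sums over zeros, and truncated exponentials as in Radziwi\l\l\ and
Soundararajan \cite{RS}.  Conditional upper bounds for mollified moments were
used in place of asymptotic formulae by Lester and Radziwi\l\l\ \cite{LR}.

\section{The Wronskian reduction}
\label{sec:reduction}

\subsection{Parameters and conventions}

We assume GRH from now on and use its standard consequences
\cite[Chapter~13]{MV}.  These are the prime number theorem for characters with
square-root error, and, for $\psi$ modulo $r$ and $s$ away from $1$, the bounds
$L(s,\psi)\ll(r|s|)^\eps$ in $\Real s\ge\half$ and
$(L'/L)(s,\psi)\ll(r|s|)^\eps$ in $\Real s\ge\half+\eps$.

Let $q_j$ be the conductor of $\chi_j$.  Sums over $\rho=\half+i\gamma$ run
over the non-trivial zeros of $L_0$, with multiplicity.  Fix
$0<\eta\le10^{-20}$ and put
\[
 \delta=\eta^{9/10},\qquad Q=\frac{q_0T}{2\pi},\qquad \cL=\log Q,\qquad
 y=Q^\eta,\qquad H=T^{1-\delta/10}.
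\]
Thus $\eta\le\delta/100$.  We always take $T$ large in terms of $\eta$ and the
characters.  Implied constants may depend on a small $\eps>0$, on a large $B$,
and on two smooth functions $\Upsilon$ and $g$ that are fixed below.  They do
not depend on $\eta$ or on the characters, except that $\ll_\eta$ allows
dependence on $\eta$ and $\ll_*$ allows dependence on both.  A quantity is
\emph{negligible} if it is $O(T^{-B})$ for every $B$.

We use the weights
\[
 \omega(s)=\exp\bigl((s-\half-iT)^2/H^2\bigr),\qquad
 w(t)=\omega(\half+it)=e^{-(t-T)^2/H^2}.
\]
In the weighted sums and integrals below, ordinates outside
$\mathcal I=[T-H\cL,T+H\cL]$ make a negligible contribution.

Write the functional equation as $L_0(s)=\Delta(s)L(1-s,\ol\chi_0)$, and put
$\vartheta(t)=\Delta(\half+it)$.  Then $|\vartheta|=1$ and
$\vartheta'/\vartheta=-i\ell$, where Stirling's formula gives
\begin{equation}\label{eq:ell}
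 \ell(t)=-\frac{\Delta'}{\Delta}(\half+it)
 =\log\frac{q_0t}{2\pi}+O(1/t)\qquad(t\ge1).
\end{equation}

\subsection{The two halves and the central piece}

For a real function $f\in C_c^\infty(\R)$, define $\widehat f$ by
$f(u)=\int\widehat f(x)e^{-iux}\,dx$, and put
\[
 f^\dagger(u)=(\half-u)f(u),\qquad f^\vee(u)=f(1-u),\qquad
 P_f(t)=\sum_{n\ge1}\frac{\chi_0(n)}{n^{1/2+it}}
 f\Bigl(\frac{\log n}{\cL}\Bigr).
\]
Fix a smooth $\Upsilon:\R\to[0,1]$ that equals $1$ on $(-\infty,-2]$ and $0$ on
$[-1,\infty)$.  Let
\[
 a(u)=\Upsilon\Bigl(\frac{u-1/2}{\delta}\Bigr)\Upsilon(-u-3),\qquad
 c(u)=1-\Upsilon\Bigl(\frac{u-1/2}{\delta}\Bigr)
       -\Upsilon\Bigl(\frac{1/2-u}{\delta}\Bigr).
\]
The function $a$ is supported in $[-2,\half-\delta]$ and equals $1$ on
$[-1,\half-2\delta]$, while $c$ is supported in $|u-\half|\le2\delta$.
Integration by parts gives
\begin{equation}\label{eq:kernels}
 \kappa(x):=|\widehat a(x)|+|\widehat{a^\dagger}(x)|
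 \ll\frac{(1+\delta|x|)^{-B}}{1+|x|},\qquad
 |\widehat c(x)|+|\widehat{c^\dagger}(x)|\ll\delta(1+\delta|x|)^{-B}.
\end{equation}
We write $A,A^\dagger,C,C^\dagger$ for $P_f$ with
$f=a,a^\dagger,c,c^\dagger$ respectively, and define
\[
 \Omega=A\ol{A^\dagger}+A^\dagger\ol A .
\]

\begin{lemma}\label{lem:afe}
Let $t\in\mathcal I$ and $s=\half+it$.  For each real $f\in C_c^\infty(\R)$
that is independent of $T$,
\begin{equation}\label{eq:Pf}
 P_f(t)=\int_{|x|\le T^\eps}\widehat f(x)L_0(s+ix/\cL)\,dx+O(T^{-B})
\end{equation}
once $T$ is large, and in particular $P_f(t)\ll T^\eps$.  Moreover
\begin{align}
 L_0(s)&=A(t)+\vartheta(t)\ol{A(t)}+C(t)+O(T^{-\delta/10+\eps}),
 \label{eq:afe0}\\
 \half L_0(s)+\cL^{-1}L_0'(s)
 &=A^\dagger(t)-\vartheta(t)\ol{A^\dagger(t)}+C^\dagger(t)
 +O(T^{-\delta/10+\eps}).\label{eq:afe1}
\end{align}
\end{lemma}

\begin{proof}
The function $\widehat f$ is entire.  Write $f(\log n/\cL)$ as an integral
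along $\Imag x=-\cL$, sum the absolutely convergent Dirichlet series, and move
back to the real line.  If $L_0=\zeta$ we cross a pole with $|x|\gg T$, whose
residue is negligible by the decay of $\widehat f$.  The same decay allows us
to truncate the integral, which proves \eqref{eq:Pf}.

We have $\widehat{f^\vee}(x)=e^{ix}\ol{\widehat f(x)}$.  For $|x|\le T^\eps$,
\eqref{eq:ell} gives
$e^{ix}\vartheta(t+x/\cL)=\vartheta(t)+O(T^{-\delta/10+\eps})$.  Applying the
functional equation inside \eqref{eq:Pf}, we find that
\begin{equation}\label{eq:reflect}
 P_{f^\vee}(t)=\vartheta(t)\ol{P_f(t)}+O(T^{-\delta/10+\eps}).
\end{equation}

Now let $b=a+a^\vee+c$, so that $b(u)=\Upsilon(u-4)$ for $u\ge0$.  By Mellin
inversion,
\[
 P_b(t)=\frac1{2\pi i}\int_{(1)}L_0(s+z)\widetilde b(z)\,dz,\qquad
 \widetilde b(z)=-\frac1z\int_2^3b'(u)Q^{uz}\,du .
\]
On $\Real z=-B$ we have $\widetilde b(z)\ll Q^{-2B}|z|^{-B-3}$ and
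$L_0(s+z)\ll(T+|z|)^{B+1}$.  The residue at $z=0$ is $L_0(s)$, and any residue
at $z=1-s$ is negligible.  Hence $P_b(t)-L_0(s)$ is negligible.  The same
argument shows that $P_{b^\dagger}(t)-\half L_0(s)-\cL^{-1}L_0'(s)$ is
negligible.  Since $b^\dagger=a^\dagger-(a^\dagger)^\vee+c^\dagger$, both
formulae follow from \eqref{eq:reflect}.
\end{proof}

\begin{lemma}\label{lem:wronskian}
If $\rho$ is a multiple zero of $L_0$ with $\gamma\in\mathcal I$, then at
$t=\gamma$
\[
 \Omega=-C\ol{A^\dagger}-C^\dagger\ol A+O(T^{-\delta/10+\eps}).
\]
\end{lemma}

\begin{proof}
The left sides of \eqref{eq:afe0} and \eqref{eq:afe1} vanish.  Multiply the
first equation by $\ol{A^\dagger}$, multiply the second by $\ol A$, and add.
The two terms containing $\vartheta$ cancel.
\end{proof}

\subsection{The mean values required}

Let $\zeta(s)^{-1/2}=\sum\lambda(n)n^{-s}$, so that $|\lambda(n)|\le1$.  Fix a
real $g\in C_c^\infty((-1,1))$ with $g(0)=1$, and put
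\begin{gather*}
 M_j(t)=\sum_{n\le y}\frac{\lambda(n)\chi_j(n)}{n^{1/2+it}}
 g\Bigl(\frac{\log n}{\log y}\Bigr),\\
 F(t)=L_1(\half+it)\ol{L_2(\half+it)}\,
 |M_0(t)|^4M_1(t)^2\ol{M_2(t)}^{\,2}.
\end{gather*}
Theorem~\ref{thm:three} will follow from Lemma~\ref{lem:wronskian} and the next
two estimates.

\begin{proposition}\label{prop:lower}
If $\eta$ is smaller than a suitable absolute constant, then
\[
 \Bigl|\sum_\rho w(\gamma)\Omega(\gamma)F(\gamma)\Bigr|\gg\eta^{-1}H\cL .
\]
\end{proposition}

\begin{proposition}\label{prop:upper}
With all functions evaluated at $\gamma$,
\begin{align}
 \sum_\rho w\,(|C|+|C^\dagger|)(|A|+|A^\dagger|)\,|F|
 &\ll\eta^{-9/10}H\cL,\label{eq:central}\\
 \sum_\rho w\,|\Omega F|^2&\ll_\eta H\cL .\label{eq:second}
\end{align}
\end{proposition}

\section{Random Euler products}
\label{sec:random}

Both propositions will be reduced to expectations of finite Euler products,
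which we evaluate in this section.

Let $X(p)$ be independent random variables, uniform on the unit circle, and
extend $X$ completely multiplicatively to the positive rationals.  A
\emph{polynomial of length $N$} is a sum
\[
 G(t)=\sum_{m,n\le N}G_{m,n}(m/n)^{-it},\qquad\sum|G_{m,n}|\le T^{O(1)}.
\]
We write $G(X)=\sum G_{m,n}X(m/n)$.  This substitution respects products and
complex conjugation.  By Kronecker's theorem, $G(X)\ge0$ whenever $G\ge0$ on
$\R$.

Let $\Theta\ge1$ and $Y=Q^\Theta$.  Define
\[
 E_j(x;\theta)=\prod_{p\le Q^\theta}
 \Bigl(1-\frac{\chi_j(p)X(p)}{p^{1/2+ix/\cL}}\Bigr)^{-1},\quad
 \bL_j=E_j(0;\Theta),\quad
 \Psi=\sum_{p\le Y}\sum_{l\ge1}\frac{\chi_0(p^l)X(p^l)\log p}{p^{l/2}} .
\]
Real powers of $E_j$ are taken factor by factor, with the principal branch.
For $f$ supported in $(-\infty,1)$, Fourier inversion gives the exact formulae
\begin{equation}\label{eq:fourier}
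 P_f(X)=\int\widehat f(x)E_0(x;1)\,dx,\qquad
 M_j(X)=\int\widehat g(\xi)E_j(\xi/\eta;\eta)^{-1/2}\,d\xi .
\end{equation}

A \emph{monomial} $\bG$ is a product of boundedly many factors
$E_j(x;\theta)^\nu$ and $\ol{E_j(x;\theta)^\nu}$.  Here the exponents $\nu$ are
real and bounded, $\theta\in\{\eta,1,\Theta\}$, and the shifts $x$ are real,
with $x=0$ whenever $\theta>1$.  Its \emph{profiles} are
\[
 \alpha_j(v)=\sum\nu e^{-ixv}\one_{v\le\theta},\qquad
 \beta_j(v)=\sum\nu e^{ixv}\one_{v\le\theta},
\]
summed over the unconjugated and the conjugated factors of index $j$
respectively.  We call $\bG$ \emph{balanced} if $\alpha_j(0)=\beta_j(0)=0$ for
every $j$.  Put
\[
 R=2+\eta\max|x|,\qquad
 \sigma(v)=\sum_{j=0}^2\alpha_j(v)\beta_j(v),\qquad
 \mathcal N=(\log y)^{\sigma(0)}
 \exp\Bigl(\Real\int_\eta^\Theta\sigma(v)\frac{dv}v\Bigr).
\]

\begin{lemma}\label{lem:euler}
The following hold uniformly for $\Theta\ge1$.
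\begin{enumerate}[label=\textup{(\roman*)}]
\item If $\bG$ is balanced, then $\E\bG\ll R^{O(1)}\mathcal N$.
\item For any monomial and $z=q_i/q_j$,
\[
 \E[X(z)\bG]\ll_*R^{O(1)}\mathcal N,\qquad
 \E[X(z)\bG\Psi]\ll_*\Theta\cL R^{O(1)}\mathcal N .
\]
The factor $\Theta$ may be omitted if $\beta_0(v)=0$ for $v>1$.
\item Suppose that $\bG$ is balanced and that $\sigma(v)=\beta_0(v)=0$ for
$v>1$.  If $\eta$ and the shifts are fixed and $T\to\infty$, then
\[
 \E\bG\to\exp\Bigl(\int_0^1\sigma(v)\frac{dv}v\Bigr),\qquad
 \frac{\E[\bG\Psi]}{\cL}\to
 \exp\Bigl(\int_0^1\sigma(v)\frac{dv}v\Bigr)\int_0^1\beta_0(v)\,dv .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\bG=\prod G_p$ and $\Psi=\sum\Psi_p$, and put $v_p=\log p/\cL$,
\[
 \alpha(p)=\sum_j\chi_j(p)\alpha_j(v_p),\qquad
 \beta(p)=\sum_j\ol\chi_j(p)\beta_j(v_p),\qquad
 \Sigma=\sum_{p\le Y}\frac{\alpha(p)\beta(p)}p .
\]
Expanding $G_p$ in powers of $X(p)/\sqrt p$ and its conjugate gives
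\begin{equation}\label{eq:local}
 \E G_p=1+\frac{\alpha(p)\beta(p)}p+O\Bigl(\frac1{p^2}\Bigr),\qquad
 \E[G_p\Psi_p]=\frac{\chi_0(p)\beta(p)\log p}p\,\E G_p
 +O\Bigl(\frac{\log p}{p^2}\Bigr).
\end{equation}
Hence $\prod\E G_p\ll e^{\Real\Sigma}$, and this remains true if finitely many
factors are omitted, with a constant depending on their number.  By
independence,
\begin{equation}\label{eq:withPsi}
 \E[\bG\Psi]=\E\bG\sum_{p\le Y}\frac{\chi_0(p)\beta(p)\log p}p
 +O(e^{\Real\Sigma}).
\end{equation}

We next estimate $\Sigma$, using that $\chi_i\ol\chi_j$ is non-principal for
$i\ne j$.  For $p\le y$, the profiles at $v_p$ differ from their values at $0$
by $O(\min(1,R\log p/\log y))$.  These primes therefore contribute $O(\log R)$
in the balanced case, and $\sigma(0)\log\log y+O(\log R)+O_*(1)$ in general.
The primes $y<p\le Q$ contribute $\int_\eta^1\sigma(v)\,dv/v+O(\log R)$.  For
$R\le y^{1/4}$ this follows from the prime number theorem by partial summation,
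and for $R>y^{1/4}$ both the sum and the integral are
$O(\log(1/\eta))=O(\log R)$.  The primes $p>Q$ involve no shifts and contribute
$\int_1^\Theta\sigma(v)\,dv/v+o(1)$.  This proves (i).

The factor $X(z)$ changes only the local expectations at primes dividing
$q_iq_j$.  The sum over $p$ in \eqref{eq:withPsi} is always $O(\Theta\cL)$.  If
$\beta_0$ vanishes for $v>1$, its terms with $p>Q$ involve only non-principal
characters and add up to $o(1)$.  This proves (ii).

In (iii), $G_p\to1$ uniformly for each fixed $p$, because the exponents of each
kind sum to zero.  By \eqref{eq:local} and dominated convergence,
$\E\bG=(1+o(1))e^\Sigma$.  The profiles are piecewise smooth and are $O(v)$
near $0$, with constants depending on the fixed shifts.  The prime number
theorem then gives $\Sigma\to\int_0^1\sigma(v)\,dv/v$, and shows that the sum in
\eqref{eq:withPsi} is $\cL(\int_0^1\beta_0+o(1))$.
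\end{proof}

\section{A twisted first moment}
\label{sec:first}

Put $\Phi_0=-L_0'/L_0$.  For a function $G(s)$ write
\[
 I(G)=\frac1{2\pi i}\int_{(5/4)}\omega(s)G(s)\,ds,\qquad
 G^*(s)=\ol{G(1-\ol s)} .
\]
Suppose that $G$ is holomorphic in $-\frac14\le\Real s\le\frac54$, apart from
possible simple poles at $0$ and $1$, and is $\ll(T+|s|)^{O(1)}$ away from
those points.  Integrate $\omega GL_0'/L_0$ around this strip.  On the left
edge use
$(L_0'/L_0)(s)=(\Delta'/\Delta)(s)-(L'/L)(1-s,\ol\chi_0)$, and move the first
term to the critical line.  Residues at $0$ and $1$ are negligible, and
$\omega^*=\omega$.  We obtain
\begin{equation}\label{eq:contour}
 \sum_\rho w(\gamma)G(\rho)
 =\frac1{2\pi}\int w(t)\ell(t)G(\half+it)\,dt
 -I(\Phi_0G)-\ol{I(\Phi_0G^*)}+O(T^{-B}).
\end{equation}

For the rest of this section let $N=T^{1/2-\delta/2}$, and let
$\cA(s)=\sum_{h\le N}\mathsf a_hh^{-s}$ and
$\cB(s)=\sum_{k\le N}\mathsf b_kk^{-s}$ have coefficients $O(T^\eps)$.  We write
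$\cA(X)=\sum\mathsf a_hX(h)/\sqrt h$, and similarly for $\cB$.  Take
\begin{equation}\label{eq:G}
 G=L_1L_2^*\cA\cB^*,
\end{equation}
which equals $L_1\ol{L_2}\cA\ol\cB$ on the critical line.  For
$t\in\mathcal I$ we have $\ell(t)=\cL+O(T^{-\delta/10}\cL)$.  Also
$\int w|G|\ll HT^\eps$, by the Lindel\"of bound and the mean-value theorem for
Dirichlet polynomials.  Thus \eqref{eq:contour} becomes
\begin{equation}\label{eq:contour2}
 \sum_\rho w(\gamma)G(\rho)=\cL I(G)-I(\Phi_0G)-\ol{I(\Phi_0G^*)}+o(H).
\end{equation}
The function $G^*$ has the same form as $G$, with $(\chi_1,\cA)$ and
$(\chi_2,\cB)$ interchanged.  The next proposition therefore evaluates all
three terms.  In it $\gamma_0$ is Euler's constant, and
\[
 V(x)=e^{-(2\pi x-T)^2/H^2},\qquad
 H_0=\int_0^\infty V(x)\,dx\sim\frac H{2\sqrt\pi}.
\]

\begin{proposition}\label{prop:first}
Let $(\Phi,\boldsymbol\Phi)$ be $(1,1)$ or $(\Phi_0,\Psi)$.  Then
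\begin{equation}\label{eq:first}
 I(\Phi G)=H_0\sum_{j=0}^2\varsigma_j\lim_{\Theta\to\infty}
 \E\Bigl[X\Bigl(\frac{q_j}{q_2}\Bigr)\boldsymbol\Phi\,
 \bL_1\bL_2\frac{\ol{\bL_j}}{\bL_j}\,\cA(X)\ol{\cB(X)}\Bigr]
 +O(T^{1-\delta/3}),
\end{equation}
where $\varsigma_2=1$, $|\varsigma_1|=1$ and $|\varsigma_0|=e^{\gamma_0}$.  The
term $j=0$ is omitted when $\Phi=1$.
\end{proposition}

\begin{proof}
\emph{Passage to additive twists.}  With $\tau$ denoting the Gauss sum,
\[
 L_2^*(s)=L(1-s,\ol\chi_2)=\frac{\tau(\ol\chi_2)}{q_2}
 \Bigl(\frac{q_2}{2\pi}\Bigr)^s\Gamma(s)
 \bigl(e^{-\pi is/2}+\chi_2(-1)e^{\pi is/2}\bigr)L_2(s).
\]
The second exponential makes a negligible contribution.  Writing
$\Phi L_1L_2\cA=\sum\mathsf c_nn^{-s}$, we have, up to a negligible error,
\[
 I(\Phi G)=\frac{\tau(\ol\chi_2)}{q_2}\sum_{k\le N}\frac{\ol{\mathsf b_k}}k
 \sum_n\mathsf c_nJ\Bigl(\frac n{kq_2}\Bigr),\qquad
 J(x)=\frac1{2\pi i}\int_{(5/4)}\omega(s)\Gamma(s)(2\pi ix)^{-s}\,ds .
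\]
Insert
$\omega(s)=\frac H{2\sqrt\pi}\int e^{-H^2v^2/4+v(s-1/2-iT)}\,dv$.  Applying the
Mellin integral for $e^{-z}$ with $\Real z>0$, and letting $z\to2\pi ix$, gives
\[
 J(x)=\frac H{2\sqrt\pi}\int e^{-H^2v^2/4-v/2-iTv}e(-xe^{-v})\,dv
 =e(-x)V(x)+O\Bigl(\frac1H+\frac x{H^2}\Bigr),
\]
where the last step uses $e^{-v}=1-v+O(v^2e^{|v|})$.  Moving the contour to the
right shows also that $J(x)\ll T(T/x)^B$, so that $x>T^{1+\eps}$ may be
ignored.  We may therefore replace $J(x)$ by $e(-x)V(x)$, at a total cost of
$O(NT^{2+\eps}/H^2)$, which is acceptable.

The Mellin transform of $V$ satisfies
$\widetilde V(s)\ll HT^{\Real s-1}(1+|s|H/T)^{-B}$ for
$\half\le\Real s\le2$.  The sum over $n$ is now
\[
 \frac1{2\pi i}\int_{(2)}\widetilde V(s)\mathcal Z_k(s)\,ds,\qquad
 \mathcal Z_k(s)=\sum_n\mathsf c_n\,e\Bigl(-\frac n{kq_2}\Bigr)
 \Bigl(\frac n{kq_2}\Bigr)^{-s}.
\]

\emph{The error term.}  Reducing $n/(kq_2)$ to lowest terms and expanding in
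characters gives
\begin{equation}\label{eq:characters}
 \mathcal Z_k(s)=\sum_{dr=kq_2}\frac{r^s}{\varphi(r)}
 \sum_{\psi\bmod r}\psi(-1)\tau(\ol\psi)
 \sum_n\frac{\mathsf c_{dn}\psi(n)}{n^s}.
\end{equation}
The sequence $\mathsf c$ is a convolution
$\mathsf f_1*\mathsf f_2*\mathsf f_3*\mathsf f_4$ of the coefficients of
$\Phi$, $L_1$, $L_2$ and $\cA$.  Extracting greatest common divisors with $d$
one variable at a time, we see that the innermost series equals
\[
 \sum_{d_1d_2d_3d_4=d}\ \prod_{i=1}^4\
 \sum_{(n,\,d_{i+1}\cdots d_4)=1}\frac{\mathsf f_i(d_in)\psi(n)}{n^s}.
\]
The second and third factors are bounded multiples of $L(s,\chi_1\psi)$ and
$L(s,\chi_2\psi)$, with some Euler factors at primes dividing $d$ removed.  The
first factor is holomorphic and $O(\cL)$ in $\Real s\ge\half$, except that when
$\Phi=\Phi_0$ and $d_1=1$ it contains the additional term
$-(L'/L)(s,\chi_0\psi)$.  All three are $\ll(T|s|)^\eps$ on
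$\Real s=\half+\eps$.  The fourth factor is a Dirichlet polynomial of length at
most $N$.  By orthogonality and Cauchy's inequality, the sum of its absolute
values over $\psi$ modulo $r$ is $\ll(r(r+N))^{1/2}T^\eps$ on that line.  Since
$|\tau(\ol\psi)|\le\sqrt r$, it follows that
$\mathcal Z_k(s)\ll(kN)^{1/2}(T|s|)^{O(\eps)}$ there.

We move the contour to $\Real s=\half+\eps$.  After summing over $k$, the new
integral contributes $\ll T^{1/2+O(\eps)}N\ll T^{1-\delta/3}$.  The only pole
crossed is at $s=1$.  It comes from the characters $\psi$ induced by
$\ol\chi_j$, where $j=1,2$, or $j=0$ if $\Phi=\Phi_0$.  It is simple because
the $\chi_j$ are distinct.

\emph{The residue.}  Fix such a $j$, fix $k$, and consider a single term
$h^{-s}$ of $\cA$.  If $\psi$ modulo $r$ is induced by $\ol\chi_j$, then
$\tau(\ol\psi)=\mu(r/q_j)\chi_j(r/q_j)\tau(\chi_j)$.  These characters
therefore contribute
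\begin{equation}\label{eq:jpart}
 \frac{\chi_j(-1)\tau(\chi_j)q_j^s}{\varphi(q_j)}
 \sum_n\frac{\mathsf f(n)u_j(nz)}{(nz)^s},\qquad z=\frac{hq_j}{kq_2},
\end{equation}
to \eqref{eq:characters}.  Here $\sum\mathsf f(n)n^{-s}=\Phi L_1L_2$, and $u_j$
is the multiplicative function on the positive rationals with
\[
 u_j(p^l)=\ol\chi_j(p)^l\quad(l\ge1),\qquad
 u_j(p^{-1})=-\frac{\chi_j(p)}{p-1},\qquad u_j(p^l)=0\quad(l\le-2).
\]
For $\Phi=1$ the series in \eqref{eq:jpart} is an Euler product
$\prod_p\mathcal U_p(s)$.  For $\Phi=\Phi_0$ it has the form
$\sum_p\mathcal V_p(s)\prod_{p'\ne p}\mathcal U_{p'}(s)$.  For all large $p$,
\[
 \mathcal U_p(s)=1+\frac{(\chi_1(p)+\chi_2(p))\ol\chi_j(p)}{p^s}
 +O(p^{-2\Real s}),\qquad
 \mathcal V_p(s)=\frac{\chi_0(p)\ol\chi_j(p)\log p}{p^s}
 +O(p^{-2\Real s}\log p).
\]
If $j=1,2$, then $\prod(1-p^{-s})\mathcal U_p$ and
$\sum\mathcal V_p/\mathcal U_p$, taken over large $p$, converge uniformly near
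$s=1$.  If $j=0$, then $\prod\mathcal U_p$ and
$\sum(\mathcal V_p/\mathcal U_p-p^{-s}\log p)$ do so.  Let $S_Y$ be the series
in \eqref{eq:jpart} at $s=1$, restricted to $Y$-smooth $n$, and let
$\Pi_Y=\prod_{p\le Y}(1-1/p)^{-1}$.  The residue of the series is then
\[
 \lim_{Y\to\infty}\frac{S_Y}{\Pi_Y}\quad(j=1,2),\qquad
 \lim_{Y\to\infty}\frac{S_Y}{\log Y}
 =e^{\gamma_0}\lim_{Y\to\infty}\frac{S_Y}{\Pi_Y}\quad(j=0).
\]
For $p\nmid q_j$, summing a geometric series gives
\[
 \sum_{l\in\mathbb Z}\frac{u_j(p^l)\ol{X(p)}^{\,l}}{p^{l/2}}
 =\frac p{p-1}\cdot
 \frac{1-\chi_j(p)X(p)/\sqrt p}{1-\ol{\chi_j(p)X(p)}/\sqrt p},
\]
while for $p\mid q_j$ the left side is $1$.  Multiply these identities over
$p\le Y$.  As $\E X(x)=\one_{x=1}$, we find for large $Y$ that
\[
 S_Y=\frac{\varphi(q_j)}{q_j}\,\frac{\Pi_Y}{\sqrt z}\,
 \E\Bigl[X(z)\boldsymbol\Phi\,\bL_1\bL_2\frac{\ol{\bL_j}}{\bL_j}\Bigr].
\]
Now restore the factors in front and sum over $h$ and $k$, noting that
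$\widetilde V(1)=H_0$.  This gives \eqref{eq:first} with
\[
 \varsigma_j=\frac{\chi_j(-1)\tau(\chi_j)\tau(\ol\chi_2)}{\sqrt{q_jq_2}},
\]
multiplied by $e^{\gamma_0}$ when $j=0$.  Finally $\varsigma_2=1$, because
$\tau(\chi_2)\tau(\ol\chi_2)=\chi_2(-1)q_2$.
\end{proof}

\section{The main term and its evaluation}
\label{sec:mainterm}

We now prove Proposition~\ref{prop:lower}.  Let $(f_1,f_2)$ be
$(a,a^\dagger)$ or $(a^\dagger,a)$.  Choose $\cA$ and $\cB$ so that, on the
critical line,
\[
 \cA=P_{f_1}M_0^2M_1^2,\qquad\cB=P_{f_2}M_0^2M_2^2 .
\]
Their lengths are at most $Q^{1/2-\delta+4\eta}\le N$, and their coefficients
are bounded by a constant times a divisor function.  The two resulting
functions \eqref{eq:G} add up to $\Omega F$ on the critical line.

By \eqref{eq:fourier}, $\cA(X)\ol{\cB(X)}$ is an integral of monomials over
$x_1,x_2,\xi_1,\dots,\xi_8$, against rapidly decreasing functions.  Put
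$m_i(v)=\half(e^{-i\xi_{2i-1}v}+e^{-i\xi_{2i}v})\one_{v\le1}$.  The non-zero
profiles of these monomials are
\begin{equation}\label{eq:profiles}
\begin{aligned}
 \alpha_0(v)&=e^{-ix_1v}\one_{v\le1}-m_1(v/\eta),&
 \alpha_1(v)&=-m_3(v/\eta),\\
 \beta_0(v)&=e^{ix_2v}\one_{v\le1}-\ol{m_2(v/\eta)},&
 \beta_2(v)&=-\ol{m_4(v/\eta)} .
\end{aligned}
\end{equation}

\subsection{The limit in $T$}

In the $j$th term of \eqref{eq:first} these monomials are multiplied by
$\bL_1\bL_2\ol{\bL_j}/\bL_j$, with the following effect.
\[
\begin{array}{ccccc}
 j&\text{extra factor}&\sigma(0)&\sigma(v),\ 1<v\le\Theta
  &\beta_0(v),\ 1<v\le\Theta\\[2pt]
 0&\bL_1\bL_2\ol{\bL_0}/\bL_0&-2&-1&1\\
 1&\ol{\bL_1}\bL_2&-2&0&0\\
 2&\bL_1\ol{\bL_2}&0&0&0
\end{array}
\]
Thus $\mathcal N\ll_\eta\Theta^{-1}\cL^{-2}$ for $j=0$, and
$\mathcal N\ll_\eta\cL^{-2}$ for $j=1$.  By Lemma~\ref{lem:euler}(ii), these
two terms contribute $O_*(H/\cL)$ to $\cL I(G)$ and to $I(\Phi_0G)$.

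For $j=2$ the monomial is balanced.  It has $\beta_1=\alpha_2=0$, so that
$\sigma=\alpha_0\beta_0$.  We apply Lemma~\ref{lem:euler}(iii) under the
integral sign, which part (ii) justifies by dominated convergence.  The term
$I(\Phi_0G^*)$ is treated identically, with the indices $1$ and $2$
interchanged; after conjugation it has $\int\alpha_0$ in place of
$\int\beta_0$.  The integrals over $\xi_5,\dots,\xi_8$ give $g(0)^4=1$.  Hence,
for fixed $\eta$, \eqref{eq:contour2} gives
\begin{equation}\label{eq:limitT}
 \sum_\rho w(\gamma)G(\rho)=(\mathcal M+o(1))H_0\cL,
\end{equation}
where
\[
 \mathcal M=\int\widehat f_1(x_1)\ol{\widehat f_2(x_2)}
 \exp\Bigl(\int_0^1\alpha_0\beta_0\frac{dv}v\Bigr)
 \Bigl(1-\int_0^1(\alpha_0+\beta_0)\,dv\Bigr)\,dx_1\,dx_2\,d\mathfrak g(\xi)
\]
and $d\mathfrak g(\xi)=\widehat g(\xi_1)\widehat g(\xi_2)
\ol{\widehat g(\xi_3)\widehat g(\xi_4)}\,d\xi_1\cdots d\xi_4$.  The number
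$\mathcal M$ does not depend on the characters.

\subsection{The limit in $\eta$}

\begin{lemma}\label{lem:M}
There is a constant $c_g\ge1$, depending only on $g$, such that
\[
 \eta\mathcal M\longrightarrow\frac{c_ge^{-\gamma_0}}{16}
 \qquad(\eta\downarrow0).
\]
\end{lemma}

\begin{proof}
Let $\varrho$ be Dickman's function, which equals $1$ on $[0,1]$.  The formula
for its Laplace transform \cite[Chapter~III.5]{Tenenbaum} gives
\[
 \mathcal E(x):=\exp\Bigl(\int_0^1(e^{-ixv}-1)\frac{dv}v\Bigr)
 =e^{-\gamma_0}\int_0^\infty\varrho(u)e^{-ixu}\,du,
\]
and clearly $|\mathcal E|\le1$.  Splitting the integral at $v=\eta$ and using
\eqref{eq:profiles}, we have
\[
 \eta\exp\Bigl(\int_0^1\alpha_0\beta_0\frac{dv}v\Bigr)
 =\mathcal E(x_1-x_2)\,e^{\mathcal Q(\eta x_1,\eta x_2)},
\]
where
\[
 \mathcal Q(z_1,z_2)=\int_0^1
 \Bigl\{\bigl(e^{-iz_1v}-m_1(v)\bigr)\bigl(e^{iz_2v}-\ol{m_2(v)}\bigr)
 +1-e^{-i(z_1-z_2)v}\Bigr\}\frac{dv}v .
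\]
For $|z_1|,|z_2|\le R$ we have $\mathcal Q\ll\log R$ and
$\partial\mathcal Q/\partial z_i\ll1$.  Replace
$\mathcal Q(\eta x_1,\eta x_2)$ by $\mathcal Q(0,0)$, and omit $m_1$ and $m_2$
from $\int(\alpha_0+\beta_0)\,dv$.  In $\eta\mathcal M$ this changes the
function being integrated against
$\widehat f_1\ol{\widehat f_2}\,d\mathfrak g$ by
$O(\eta(1+|x_1|+|x_2|)R^{O(1)})$.  By \eqref{eq:kernels} the total error is
$O((\eta/\delta)\log(1/\delta))$, which tends to zero.

The integral now factors.  The $\xi$-integral is
$c_g=\int e^{\mathcal Q(0,0)}\,d\mathfrak g(\xi)$.  By \eqref{eq:fourier} and
Lemma~\ref{lem:euler},
\[
 c_g=\lim_{T\to\infty}\E\bigl|E_0(0;\eta)M_0(X)^2\bigr|^2\ge1,
\]
since $E_0(0;\eta)M_0(X)^2$ has mean $1$.  By Fourier inversion, the
$x$-integral is
\[
 e^{-\gamma_0}\int_0^\infty\varrho(u)\Bigl\{f_1(u)f_2(u)
 -\int_0^1\bigl(f_1(u+v)f_2(u)+f_1(u)f_2(u+v)\bigr)\,dv\Bigr\}\,du .
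\]
As $f_1$ and $f_2$ vanish beyond $\half$, this equals
\[
 e^{-\gamma_0}\Bigl(\int_0^\infty aa^\dagger
 -\int_0^\infty a\int_0^\infty a^\dagger\Bigr)
 =e^{-\gamma_0}\Bigl(\frac18-\frac12\cdot\frac18\Bigr)+O(\delta).\qedhere
\]
\end{proof}

Adding \eqref{eq:limitT} for the two choices of $(f_1,f_2)$ and applying
Lemma~\ref{lem:M} proves Proposition~\ref{prop:lower}.

\section{The central piece and the second moment}
\label{sec:upper}

In this section $\Theta=1$, and $\|\cdot\|_m$ is the $L^m$ norm of a random
variable.  We shall use Hoeffding's inequality in the following form.  If $S$
is a sum of independent centred real variables, bounded in absolute value by
numbers whose squares sum to $\mathsf v$, then
\begin{equation}\label{eq:hoeffding}
 \E e^{uS}\le e^{u^2\mathsf v/2}\quad(u\in\R),\qquad
 \|S\|_m\ll\sqrt{m\mathsf v}\quad(m\ge1).
\end{equation}

\subsection{Transfer to the random model}

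\begin{lemma}\label{lem:transfer}
Let $\mathcal K=1+|\Psi|/\cL$.  Then $\|\mathcal K\|_m\ll_m1$ for each $m\ge1$.
Every non-negative polynomial $G$ of length $T^{3/4}$ satisfies
\[
 \sum_\rho w(\gamma)G(\gamma)\ll H\cL\,\E[G(X)\mathcal K]+T^{-B}.
\]
\end{lemma}

\begin{proof}
The first assertion follows from \eqref{eq:hoeffding}, since
$\sum_{p\le Q}(\log p)^2/p\ll\cL^2$.  For the second, apply \eqref{eq:contour}
to $x^{1/2-s}$, where $x$ is a ratio of positive integers not exceeding
$T^{3/4}$.  We have
\[
 I(\Phi_0x^{1/2-s})=\frac H{2\sqrt\pi}\sum_{r\ge1}
 \frac{\Lambda(r)\chi_0(r)}{\sqrt r}(rx)^{-iT}e^{-H^2\log^2(rx)/4}.
\]
Unless $rx=1$ we have $|\log rx|\gg T^{-3/4}$.  The right side is therefore
$\frac H{2\sqrt\pi}\E[X(x)\Psi]$, up to a negligible error.  In the same way
the conjugate term gives $\frac H{2\sqrt\pi}\E[X(x)\ol\Psi]$.  Repeated
integration by parts shows that $\int w(t)\ell(t)x^{-it}\,dt$ is negligible
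unless $x=1$.  By linearity,
\[
 \sum_\rho w(\gamma)G(\gamma)
 =\frac H{2\sqrt\pi}\,\E\bigl[G(X)(\cL+O(1)-2\Real\Psi)\bigr]+O(T^{-B}),
\]
and the lemma follows because $G(X)\ge0$.
\end{proof}

To apply this to $L$-functions we use the following form of Harper's method.
It is proved in Appendix~\ref{app:majorant}.

\begin{lemma}\label{lem:majorant}
For $j=0,1,2$ there is a non-negative polynomial $D_j$ of length $T^{1/100}$
such that $|L_j(\half+it)|\le D_j(t)$ for $T/2\le t\le2T$, and
\[
 \bigl\|D_j(X)/|E_j(0;1)|\bigr\|_m\ll_m1\qquad(m\ge1).
\]
\end{lemma}

\subsection{Proof of Proposition~\ref{prop:upper}}

Define the non-negative polynomials
\[
 D(t)=\int\kappa(x)D_0(t+x/\cL)\,dx,\qquad U=DD_1D_2|M_0M_1M_2|^2 .
\]
By \eqref{eq:Pf} and Lemma~\ref{lem:majorant}, the following hold on
$\mathcal I$, up to negligible errors:
\begin{equation}\label{eq:pointwise}
 |A|+|A^\dagger|\le D,\qquad(|A|+|A^\dagger|)|F|\le|M_0|^2U,\qquad
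 |\Omega F|\le D|M_0|^2U .
\end{equation}
We treat the term containing $C$ in \eqref{eq:central}; the argument for
$C^\dagger$ is identical.  By Cauchy's inequality this term is at most
\begin{equation}\label{eq:cauchy}
 \Bigl(\sum_\rho wU\Bigr)^{1/2}
 \Bigl(\sum_\rho w|C|^2|M_0|^4U\Bigr)^{1/2}+O(T^{-B}).
\end{equation}
Both $U$ and $|C|^2|M_0|^4U$ are non-negative polynomials of length $T^{3/4}$.
Put
\begin{align*}
 Z_1(x)&=|E_0(x;1)E_1(0;1)E_2(0;1)|\,|M_0(X)M_1(X)M_2(X)|^2,\\
 Z_2(x)&=|C(X)|^2|M_0(X)|^4Z_1(x).
\end{align*}
Translating $t$ by $x/\cL$ replaces $X(p)$ by $X(p)p^{-ix/\cL}$, which leaves
the joint distribution unchanged.  Lemmas~\ref{lem:transfer}
and~\ref{lem:majorant} therefore bound the two sums in \eqref{eq:cauchy} by
\begin{equation}\label{eq:toZ}
 \ll H\cL\int\kappa(x)\,\E[Z_i(x)\mathcal K_x]\,dx+T^{-B}\qquad(i=1,2),
\end{equation}
where $\mathcal K_x\ge0$ and $\|\mathcal K_x\|_m\ll_m1$ uniformly in $x$.

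Write $|E_j|=E_j^{1/2}\ol{E_j^{1/2}}$ and use \eqref{eq:fourier}.  This
expresses $Z_1$, $Z_2$ and their squares as integrals of balanced monomials, to
which Lemma~\ref{lem:euler}(i) applies.  Let $R_x=2+\eta|x|$.  The dependence
of $R$ on the remaining shifts is absorbed by the decay of $\widehat g$ and
$\widehat c$, since $\eta\le\delta$.  Using only $\sigma(v)\ll1$, we get
\begin{equation}\label{eq:crude}
 \E Z_i(x)^2\ll(R_x/\eta)^{O(1)}.
\end{equation}
For $Z_1$ we have $\sigma(v)=\frac34$ on $(\eta,1]$, and so
\begin{equation}\label{eq:Z1}
 \E Z_1(x)\ll\eta^{-3/4}R_x^{O(1)}.
\end{equation}
For $Z_2$, let $x_1$ and $x_2$ be the shifts arising from $C$ and $\ol C$.  On
$(\eta,1]$,
\[
 \Real\sigma(v)=\tfrac34+\cos((x_1-x_2)v)
 +\half\cos((x_1-x)v)+\half\cos((x_2-x)v).
\]
We have
\[
 \exp\Bigl(\int_\eta^1\cos(zv)\frac{dv}v\Bigr)
 \ll\Xi(z):=1+\frac1{\eta(1+|z|)} .
\]
With $\mathfrak m(z)=\delta(1+\delta|z|)^{-2}$ we also have, uniformly in $z'$,
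\[
 \int\mathfrak m(z)\,\Xi(z-z')\,dz\ll\frac\delta\eta\log\frac1\delta .
\]
By \eqref{eq:kernels} and the inequality of the arithmetic and geometric means,
\begin{align}
 \E Z_2(x)&\ll\eta^{-3/4}R_x^{O(1)}\iint\mathfrak m(x_1)\mathfrak m(x_2)\,
 \Xi(x_1-x_2)\bigl(\Xi(x_1-x)+\Xi(x_2-x)\bigr)\,dx_1\,dx_2\notag\\
 &\ll\eta^{-3/4}\Bigl(\frac\delta\eta\log\frac1\delta\Bigr)^2R_x^{O(1)}
 \ll\eta^{-19/20-\eps}R_x^{O(1)}.\label{eq:Z2}
\end{align}

H\"older's inequality gives
\[
 \E[Z_i\mathcal K_x]\le(\E Z_i)^{1-\eps}(\E Z_i^2)^{\eps/2}
 \|\mathcal K_x\|_{2/\eps},
\]
and $\int\kappa(x)R_x^{O(1)}\,dx\ll\log(1/\delta)$ by \eqref{eq:kernels}.  It
follows from \eqref{eq:toZ}--\eqref{eq:Z2} that the two sums in
\eqref{eq:cauchy} are $\ll\eta^{-3/4-O(\eps)}H\cL$ and
$\ll\eta^{-19/20-O(\eps)}H\cL$.  Their geometric mean is
$\ll\eta^{-17/20-O(\eps)}H\cL$.  Taking $\eps$ to be a small absolute constant
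proves \eqref{eq:central}.

For \eqref{eq:second}, use \eqref{eq:pointwise} and apply
Lemma~\ref{lem:transfer} to
\[
 (D|M_0|^2U)^2=(D|M_0|^2)^4(D_1|M_1|^2)^2(D_2|M_2|^2)^2 .
\]
For each fixed integer $m$, the $m$th power of $|E_j(x;1)||M_j(X)|^2$ is an
integral of balanced monomials.  Its expectation is therefore
$\ll_m(R_x/\eta)^{O_m(1)}$.  By Lemma~\ref{lem:majorant} and the inequalities
of H\"older and Minkowski, every fixed moment of $D(X)|M_0(X)|^2$ and of
$D_j(X)|M_j(X)|^2$ is $O_\eta(1)$.  A final application of H\"older's
inequality proves \eqref{eq:second}.\qed

\subsection{The proportion of simple zeros}

\begin{proof}[Proof of Theorem~\ref{thm:three}]
Let $\mathcal G$ be the set of zeros satisfying \eqref{eq:good}.  If
$\rho\notin\mathcal G$, then either $F(\gamma)=0$ or $\rho$ is a multiple zero
of $L_0$.  On $\mathcal I$, the trivial bound $M_j\ll y^{1/2}$ gives
$F\ll T^{4\eta+\eps}\le T^{\delta/25+\eps}$.  Hence
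Lemma~\ref{lem:wronskian} and \eqref{eq:central} imply that
\[
 \sum_{\rho\notin\mathcal G}w(\gamma)|\Omega(\gamma)F(\gamma)|
 \ll\eta^{-9/10}H\cL .
\]
The implied constants here and in Proposition~\ref{prop:lower} are absolute.
We may therefore fix an absolute $\eta$ for which
\[
 \sum_{\rho\in\mathcal G}w(\gamma)|\Omega(\gamma)F(\gamma)|\ge H\cL
\]
for all large $T$.  Cauchy's inequality and \eqref{eq:second} now give
\[
 \frac1H\sum_{\rho\in\mathcal G}e^{-(\gamma-T)^2/H^2}\gg\log T,
\]
with an absolute constant.  Integrate this over $T_1/2\le T\le3T_1/4$.  Each
zero contributes $O(1)$, and the zeros with $\gamma\notin(0,T_1]$ contribute
$o(1)$ in all.  Thus $\gg T_1\log T_1$ zeros of $\mathcal G$ have
$0<\gamma\le T_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We have $\zeta_K(s)=\zeta(s)L(s,\chi)L(s,\ol\chi)$ for a primitive character
$\chi$ of order three.  The characters $1,\chi,\ol\chi$ are distinct, and each
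zero supplied for them by Theorem~\ref{thm:three} is a simple zero of
$\zeta_K(s)$.  Since $N_K(T)\sim\frac3{2\pi}T\log T$, the theorem follows.
\end{proof}

\appendix
\section{A polynomial majorant for Dirichlet $L$-functions}
\label{app:majorant}

This appendix proves Lemma~\ref{lem:majorant}.  The decomposition is that of
Harper \cite{Harper}.  We give the details because we need a pointwise majorant
that can afterwards be multiplied by the long polynomial $|C|^2$.

Fix $j$, write $\chi=\chi_j$, and put $W(v)=e^{-v}\max(1-v,0)$.  For
$T/2\le t\le2T$ and $1<x\le T$,
\begin{equation}\label{eq:sound}
 \log|L(\half+it,\chi)|\le\Real\sum_{p\le x}\sum_{l=1}^2
 \frac{\chi(p)^l}{l\,p^{l(1/2+it)}}W\Bigl(\frac{l\log p}{\log x}\Bigr)
 +\frac{2\log T}{\log x}+O(1).
\end{equation}
For $x\ge e^2$ this is the main proposition of \cite{Sound} when $\chi$ is
trivial, and \cite[Theorem~2.1]{Chandee} otherwise.  In both we take their
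parameter $\lambda$ to be $1$ and absorb the higher prime powers into $O(1)$.
For $x<e^2$ it follows from the convexity bound.

\subsection{Construction}

Let $\theta_0$ be a small absolute constant.  Put $\theta_k=\theta_0e^{-k}$ and
$x_k=T^{\theta_k}$, and let $k_0$ be the least index with $x_{k_0}<2$.  For
$0\le i\le k<k_0$, let $\cP_{i,k}(t)$ be the part of the first term on the
right of \eqref{eq:sound}, with $x=x_i$, that comes from $x_{k+1}<p\le x_k$.
It is a real polynomial of length $x_k^2$.  For an absolute constant $C_0$,
\begin{equation}\label{eq:blocks}
 |L(\half+it,\chi)|\le C_0e^{2/\theta_i}
 \prod_{i\le k<k_0}e^{\cP_{i,k}(t)}\qquad(0\le i\le k_0).
\end{equation}
Put $h_k=\lceil\theta_k^{-3/4}\rceil$, $n_k=\lceil10^{-3}/\theta_k\rceil$ and
\[
 \mathcal T_k(z)=\sum_{r<2h_k}\frac{z^r}{r!}+e^{h_k}\frac{z^{2h_k}}{(2h_k)!}.
\]
By Taylor's theorem, $\mathcal T_k(z)\ge e^z$ for $z\le h_k$, and for every
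real $z$
\begin{equation}\label{eq:taylor}
 0<\mathcal T_k(z)\le e^z+e^{h_k}\frac{z^{2h_k}}{(2h_k)!}.
\end{equation}
Define $\mathcal R_0=1$,
$\mathcal R_i=\sum_{i'<i}(\cP_{i',i-1}/h_{i-1})^{2n_{i-1}}$ for $i\ge1$, and
\[
 D_j=C_0\sum_{i=0}^{k_0}e^{2/\theta_i}\,\mathcal R_i
 \prod_{i\le k<k_0}\mathcal T_k(\cP_{i,k}).
\]
Every term is non-negative.  Given $t$, choose the least $i\le k_0$ such that
$\cP_{i',k}(t)\le h_k$ whenever $i\le k<k_0$ and $i'\le k$.  Then
$\mathcal R_i(t)\ge1$, and \eqref{eq:blocks} shows that the $i$th term alone is
at least $|L(\half+it,\chi)|$.

The length of $D_j$ is at most $T$ to the power
\[
 4\sum_kh_k\theta_k+4\max_kn_k\theta_k\le0.004+O(\theta_0^{1/4}),
\]
and this exponent is below $1/100$ when $\theta_0$ is small.  The absolute
values of the coefficients of $\cP_{i,k}$ sum to at most $x_k^2$, and
$1/\theta_{k_0}\ll\log T$.  Hence the absolute values of the coefficients of
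$D_j$ sum to $T^{O(1)}$.

\subsection{Moments}

We now evaluate all polynomials at $X$.  Since
$\sum_{x_{k+1}<p\le x_k}1/p\ll1$, inequality \eqref{eq:hoeffding} applies to
each $\cP_{i,k}$ with $\mathsf v\ll1$.  By \eqref{eq:taylor} and H\"older's
inequality,
\[
 \bigl\|\mathcal T_k(\cP_{i,k})e^{-\cP_{i,k}}\bigr\|_m
 \le1+\frac{e^{h_k}}{(2h_k)!}\|\cP_{i,k}\|_{4mh_k}^{2h_k}
 \bigl\|e^{-\cP_{i,k}}\bigr\|_{2m}\le1+O_m(2^{-h_k}).
\]
Different values of $k$ involve disjoint sets of primes, so
\begin{equation}\label{eq:A1}
 \Bigl\|\prod_{i\le k<k_0}\mathcal T_k(\cP_{i,k})e^{-\cP_{i,k}}\Bigr\|_m\ll_m1 .
\end{equation}
Next, $n_{i-1}\asymp1/\theta_i$ and $n_{i-1}/h_{i-1}^2\ll\theta_i^{1/2}$.  Thus,
for an absolute constant $C_1$ and $i\ge1$,
\begin{equation}\label{eq:A2}
 \|\mathcal R_i\|_m\le i\,(C_1m\theta_i^{1/2})^{n_{i-1}}
 \ll_me^{-3/\theta_i}.
\end{equation}
Finally, $\sum_{k\ge i}\cP_{i,k}-\log|E_j(0;1)|$ is a sum of independent
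centred variables indexed by the primes $p\le Q$.  The term belonging to $p$ is
$\ll\log p/(\sqrt p\log x_i)+1/p$ if $p\le x_i$, and $\ll p^{-1/2}$ otherwise.
So \eqref{eq:hoeffding} applies with $\mathsf v\ll1+i$, and gives
\begin{equation}\label{eq:A3}
 \Bigl\||E_j(0;1)|^{-1}\prod_{i\le k<k_0}e^{\cP_{i,k}}\Bigr\|_m
 \le e^{O_m(1+i)} .
\end{equation}
Combining \eqref{eq:A1}--\eqref{eq:A3}, with $3m$ in place of $m$, we conclude
that
\[
 \bigl\|D_j(X)/|E_j(0;1)|\bigr\|_m
 \ll_m\sum_{i\ge0}\exp\bigl(-e^i/\theta_0+O_m(1+i)\bigr)\ll_m1 .
\]
This proves Lemma~\ref{lem:majorant}.\qed

\end{document}
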